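\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\ram}{\mathsf c}
\newcommand{\Maj}{\mathfrak M}
\newcommand{\Alac}{A_{\textup{lac}}}

\title[Lacunary Discrete Spherical Averages]
{A Short Proof of the Lacunary Discrete Spherical Maximal Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A_\lambda$ be the average over the lattice points on the sphere of radius
$\lambda$. Kesler, Lacey and Mena showed that, whenever the integers
$\lambda_k^2$ are lacunary,
\[
\bigl\| \sup_k |A_{\lambda_k} f| \bigr\|_{\ell^p(\Z^d)}
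\lesssim \|f\|_{\ell^p(\Z^d)}, \qquad p>\tfrac{d-2}{d-3},\ d\ge5 .
\]
We give a short proof in which the only maximal inequality quoted is that of
Hardy and Littlewood. The argument adapts to highly composite radii. With one
further step it gives the range $p>\frac{d-1}{d-2}$, which we show is best
possible.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We give a direct proof of the $\ell^p$ inequalities for discrete spherical
averages along lacunary radii. For $\lambda^2\in\mathbb N$, let $s_\lambda$ count
the $n\in\Z^d$ with $|n|=\lambda$, and put
\[
A_\lambda f(x)=s_\lambda^{-1}\sum_{|n|=\lambda}f(x-n).
\]
Throughout, $d\ge5$, so that the classical estimate
\begin{equation}\label{e:s}
s_\lambda\simeq\lambda^{d-2}
\end{equation}
holds for every radius. The supremum over all radii was first studied by Magyar
\cite{M}. By the theorem of Magyar, Stein and Wainger \cite{MSW}, it is bounded
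on $\ell^p$ exactly when $p>\frac d{d-2}$.

Call the radii $\Lambda=\{\lambda_k\}$ \emph{lacunary} if the $\lambda_k^2$ are
positive integers with $\lambda_{k+1}^2\ge2\lambda_k^2$, and write
$\Alac f=\sup_{\lambda\in\Lambda}|A_\lambda f|$. Our main purpose is to reprove
this result of Kesler, Lacey and Mena \cite{KLM}.

\begin{theorem}\label{t:lac}
If $d\ge5$ and $\Lambda$ is lacunary, then $\Alac$ is bounded on $\ell^p(\Z^d)$
for every $p>\frac{d-2}{d-3}$.
\end{theorem}

Special sequences had been treated earlier by Hughes \cite{H}. The proof in
\cite{KLM} starts from the asymptotic formula of \cite{MSW} for the multiplier of
$A_\lambda$. It quotes the maximal estimates of \cite{MSW} for the error term and
for the main terms, the latter resting on a transference principle and Stein's
spherical maximal theorem. It also needs stationary phase and the Euclidean
lacunary spherical maximal theorem. A second proof, by Cook and Hughes \cite{CH},
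covers more general forms. It too passes through an asymptotic formula and
Euclidean maximal theorems. The proof in \S\ref{s:lac} uses none of these tools.

\bigskip

Two further results come from the same argument. The first is the other theorem
of \cite{KLM}, which extends work of Cook \cite{C}. See \cite{LLLS} for endpoint
versions.

\begin{theorem}\label{t:HC}
Let $d\ge5$ and $\lambda_k^2=\mu_k!$, where the positive integers $\mu_k$
increase and $\log\mu_k/\log k\to\infty$. Then $\sup_k|A_{\lambda_k}f|$ is
bounded on $\ell^p(\Z^d)$ for every $p>1$.
\end{theorem}

The second appears to be new. It identifies the best exponent in
Theorem~\ref{t:lac}, answering a question in \cite{KLM}.

\begin{theorem}\label{t:sharp}
Let $d\ge5$. For every lacunary $\Lambda$, the operator $\Alac$ is bounded on
$\ell^p(\Z^d)$ when $p>\frac{d-1}{d-2}$. There is a lacunary $\Lambda$ for which
it is unbounded whenever $1\le p\le\frac{d-1}{d-2}$.
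\end{theorem}

Anderson and Madrid \cite{AM} gave the range $p>\frac{d+1}{d-1}$. A construction
of Zienkiewicz, extended in \cite{CH}, shows that boundedness can fail for
$p<\frac d{d-1}$. Boundedness for all $p>\frac d{d-1}$ was conjectured in
\cite{CH,H26}, and Theorem~\ref{t:sharp} disproves this.

\bigskip

We keep two ideas from \cite{KLM}. One is to split the operator into a part
estimated near $\ell^1$ and a part estimated in $\ell^2$, after Bourgain
\cite{B85} and Ionescu \cite{I}. The other is to apply H\"older's inequality
against a high moment of Ramanujan sums.

The simplification is that we never approximate the multiplier. We write the
sphere exactly as an integral of modulated Gaussians, as in \cite{M,MSW}, cut the
circle into two sets, and use no cancellation along any arc. The Euclidean sphere
then never appears, and each of the two sets is handled by the Hardy--Littlewood
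maximal function. Lyall, Magyar, Newman and Woolfitt \cite{LMNW} earlier avoided
transference, in a different way, for the $\ell^2$ bound on the full supremum.

Theorem~\ref{t:lac} is proved completely in \S\ref{s:lac}. Theorems~\ref{t:HC}
and~\ref{t:sharp} are proved in \S\ref{s:HC} and \S\ref{s:sharp}, which are
independent of each other.

\section{General Lacunary Sequences}\label{s:lac}

The theorem follows from the decomposition below. Implied constants may depend on
$d$, $p$ and $\epsilon$.

\begin{lemma}\label{l:key}
Let $0<\epsilon<1$, let $N\ge2$ be an integer, and let $f\ge0$ be finitely
supported. Then $\Alac f\le M_1+M_2$, where
\[
\|M_1\|_{1+\epsilon}\lesssim N^{1+\epsilon}\|f\|_{1+\epsilon},
\qquad
\|M_2\|_2\lesssim N^{\frac{4-d}2}\|f\|_2 .
\]
\end{lemma}

Indeed, for a finite set $F$ and $0<\beta<1$, Chebyshev's inequality gives
\begin{equation}\label{e:level}
|\{\Alac\one_F>\beta\}|\lesssim
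\bigl[(N^{1+\epsilon}/\beta)^{1+\epsilon}+N^{4-d}\beta^{-2}\bigr]\,|F| .
\end{equation}
With $N\simeq\beta^{-1/(d-3)}$, the bracket is
$O(\beta^{-(1+\epsilon)^2\frac{d-2}{d-3}})$. For $\beta\ge1$ the level set is
empty. So $\Alac$ is of restricted weak type $(p,p)$ for all
$p>\frac{d-2}{d-3}$, and Marcinkiewicz interpolation \cite[Chapter~V]{SW} gives
Theorem~\ref{t:lac}.

We now prove the lemma. Fix an integer $j\ge8$ whose conjugate exponent satisfies
$j'<1+\epsilon$. There are $O(\log N)$ radii $\lambda\le N^j$ in $\Lambda$, and
each $A_\lambda$ is a contraction on $\ell^{1+\epsilon}$. We put the sum of these
averages into $M_1$.

For the other radii we use an exact formula. Write $e(x)=e^{2\pi ix}$ and
$\T=\R/\Z$, and set
\[
g_\lambda(n)=\lambda^{-d}e^{-\pi|n|^2/\lambda^2},
\qquad
S_{\lambda,\alpha}(n)=\lambda^2g_\lambda(n)\,e\bigl(\alpha(|n|^2-\lambda^2)\bigr).
\]
By the Hardy--Littlewood theorem, $\mathcal Mf=\sup_{\lambda\ge1}g_\lambda*|f|$
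is bounded on $\ell^p(\Z^d)$ for all $p>1$. Since
$\int_\T S_{\lambda,\alpha}(n)\,d\alpha=e^{-\pi}\lambda^{2-d}\one_{|n|=\lambda}$,
the estimate \eqref{e:s} gives
\begin{equation}\label{e:exact}
A_\lambda f\simeq\int_\T S_{\lambda,\alpha}*f\;d\alpha .
\end{equation}
We substitute $\alpha=a/q+t/\lambda^2$, with $a\in\Z_q^\times$ and $t\in\R$. Then
\begin{equation}\label{e:sub}
S_{\lambda,\alpha}\,d\alpha=e(-\alpha\lambda^2)\,P_{a/q}\,g_{\lambda,t}\,dt,
\end{equation}
where $P_{a/q}(n)=e(a|n|^2/q)$ and
$g_{\lambda,t}(n)=g_\lambda(n)\,e(t|n|^2/\lambda^2)$. Put
\[
\langle t\rangle=\max(1,|t|),\qquad h(q,t)=q\langle t\rangle .
\]
Let $\Maj_\lambda\subset\T$ be the set of $\alpha$ which can be written in this
way with $h(q,t)\le N$. It is a union of arcs with centers $a/q$, $q\le N$, and
half-lengths $N/(q\lambda^2)$. Distinct centers $a/q$ and $a'/q'$ are at least
$1/(qq')$ apart, so the arcs are disjoint when $\lambda^2>2N^2$. The integral over
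$\Maj_\lambda$ goes into $M_1$, and the remaining integral into $M_2$.

\medskip
\noindent\emph{The major arcs.}
Let $\ram_q(m)=\sum_{a\in\Z_q^\times}e(am/q)$ be the Ramanujan sum. For
$\lambda>N^j$, the kernel of the integral over $\Maj_\lambda$ is
\begin{equation}\label{e:K}
K_\lambda(n)=\sum_q\int_{h(q,t)\le N}
e(-t)\,\ram_q(|n|^2-\lambda^2)\,g_{\lambda,t}(n)\,dt .
\end{equation}
Taking absolute values,
\[
|K_\lambda(n)|\le2N\,g_\lambda(n)\,W_N(|n|^2-\lambda^2),
\qquad
W_N(m)=\sum_{q\le N}\frac{|\ram_q(m)|}q .
\]
The weight $W_N$ has small moments, as we show at the end of the section.

\begin{lemma}\label{l:Ram}
If $\lambda^2\ge N^j$ is an integer, then
$\sum_{n\in\Z^d}g_\lambda(n)\,W_N(|n|^2-\lambda^2)^j\lesssim N^\epsilon$.
\end{lemma}

By H\"older's inequality, therefore,
\begin{equation}\label{e:major}
N\sum_{n}g_\lambda(n)\,W_N(|n|^2-\lambda^2)\,f(x-n)
\lesssim N^{1+\epsilon}\bigl[\mathcal M(f^{j'})(x)\bigr]^{1/j'} .
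\end{equation}
The right side does not depend on $\lambda$. As $j'<1+\epsilon$, its
$\ell^{1+\epsilon}$ norm is $O(N^{1+\epsilon}\|f\|_{1+\epsilon})$. This finishes
the estimate for $M_1$.

\medskip
\noindent\emph{The minor arcs.}
Here we need one $\ell^2$ inequality, also proved below.

\begin{lemma}\label{l:L2}
Let $t\in\R$, and let $P(n)=\sum_{\ell\in\Z_q^d}G(\ell)\,e(\ell\cdot n/q)$, where
$|G|\le B$. Define
\[
T_{P,t}f=\sup_{\lambda\in\Lambda,\ \lambda\ge h(q,t)}|(Pg_{\lambda,t})*f| .
\]
Then $\|T_{P,t}f\|_2\lesssim B\langle t\rangle^{\frac{1-d}2}\|f\|_2$ for all
$f\in\ell^2(\Z^d)$.
\end{lemma}

For $P=P_{a/q}$ the coefficients are normalized quadratic Gauss sums, so that
\begin{equation}\label{e:Gauss}
|G(\ell)|\le\bigl(\gcd(2,q)/q\bigr)^{d/2}.
\end{equation}
By Dirichlet's approximation theorem, every $\alpha\in\T$ equals
$a/q+t/\lambda^2$ with $a\in\Z_q^\times$, $q\le\lambda$ and $|t|\le\lambda/q$.
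Thus $h(q,t)\le\lambda$, and if $\alpha\notin\Maj_\lambda$, then also $h(q,t)>N$.
So by \eqref{e:sub},
\[
\sup_{\lambda\in\Lambda}\int_{\T\setminus\Maj_\lambda}|S_{\lambda,\alpha}*f|\,d\alpha
\le\sum_{q\ge1}\sum_{a\in\Z_q^\times}\int_{h(q,t)>N}T_{P_{a/q},t}f\;dt .
\]
By Lemma~\ref{l:L2} and \eqref{e:Gauss}, the $q$th term has $\ell^2$ norm
$O(w_q\|f\|_2)$, where
\begin{equation}\label{e:w}
w_q=q^{1-\frac d2}\int_{h(q,t)>N}\langle t\rangle^{\frac{1-d}2}\,dt
\lesssim q^{-\frac12}\max(q,N)^{\frac{3-d}2}.
\end{equation}
Since $d\ge5$, we can sum over $q$ to get
\begin{equation}\label{e:minor}
\Bigl\|\sup_{\lambda\in\Lambda}\int_{\T\setminus\Maj_\lambda}
|S_{\lambda,\alpha}*f|\,d\alpha\Bigr\|_2\lesssim N^{\frac{4-d}2}\|f\|_2 .
\end{equation}
This is the estimate for $M_2$. It remains to prove the two auxiliary lemmas.

\begin{proof}[Proof of Lemma~\ref{l:L2}]
We factor out the coefficients $G$, as in \cite{MSW}, and compare with a positive
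kernel by a square function. Assume $B=1$. Put $h=h(q,t)$ and $z=1-2it$, so that
$|z|\simeq\langle t\rangle$ and
$g_{\lambda,t}(n)=\lambda^{-d}e^{-\pi z|n|^2/\lambda^2}$. With
$\widehat f(\xi)=\sum_nf(n)e(-n\cdot\xi)$, Poisson summation gives
\begin{equation}\label{e:Poisson}
\widehat{Pg_{\lambda,t}}(\xi)=z^{-d/2}\sum_{\ell\in\Z^d}G(\ell)\,e^{-u_\ell/z},
\qquad u_\ell=\pi\lambda^2|\xi-\ell/q|^2 .
\end{equation}
Since $\operatorname{Re}(1/z)=|z|^{-2}\le1$, and $e^{-y}\lesssim y^{-d}$ for
$y>0$,
\begin{equation}\label{e:tail}
e^{-u_\ell}\le|e^{-u_\ell/z}|=e^{-u_\ell/|z|^2}
\lesssim(h/\lambda)^{2d}\,|q\xi-\ell|^{-2d}.
\end{equation}

The case $G\equiv1$, $t=0$ of \eqref{e:Poisson} shows that
$H_\lambda=q^d\one_{q\Z^d}\,g_\lambda$ has multiplier $\sum_\ell e^{-u_\ell}$.
Also $H_\lambda(qn)=g_{\lambda/q}(n)$. Applying the $\ell^2$ bound for
$\mathcal M$ on each coset of $q\Z^d$, we find that
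\begin{equation}\label{e:H}
\bigl\|\sup_{\lambda\ge q}|H_\lambda*\phi|\bigr\|_2\lesssim\|\phi\|_2 .
\end{equation}

Let $\ell_0=\ell_0(\xi)$ be the lattice point nearest to $q\xi$, which is unique
for almost every $\xi$. The function $G(\ell_0(\xi))$ is $\Z^d$-periodic, so
$\widehat\phi=G(\ell_0)\widehat f$ defines a function with
$\|\phi\|_2\le\|f\|_2$. The difference
$z^{d/2}(Pg_{\lambda,t})*f-H_\lambda*\phi$ has Fourier transform
$m_\lambda\widehat f$, where
\[
m_\lambda(\xi)=\sum_{\ell\in\Z^d}
\bigl[G(\ell)\,e^{-u_\ell/z}-G(\ell_0)\,e^{-u_\ell}\bigr].
\]
The terms $\ell\ne\ell_0$ have $|q\xi-\ell|\ge\frac12$, so by \eqref{e:tail} they
add up to $O(h/\lambda)$ when $\lambda\ge h$. With $u=u_{\ell_0}$, the remaining
term is at most $|e^{-u/z}-e^{-u}|\le2\min(1,u,|z|^2/u)$. Hence
\[
|m_\lambda(\xi)|^2\lesssim\min(u,|z|^2/u)+(h/\lambda)^2 .
\]
For fixed $\xi$, both $u$ and $\lambda^2$ at least double from one radius to the
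next. Summing geometric series gives
$\sum_{\lambda\in\Lambda,\,\lambda\ge h}|m_\lambda(\xi)|^2\lesssim|z|$. Bound the
supremum of the differences by their $\ell^2$ sum in $\lambda$. Then Plancherel's
theorem and \eqref{e:H} give
$|z|^{d/2}\|T_{P,t}f\|_2\lesssim(1+|z|^{1/2})\|f\|_2$, as required.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:Ram}]
We reduce to the moments of a truncated divisor function, as in Bourgain
\cite{B93}. The M\"obius formula for Ramanujan sums gives
$|\ram_q(m)|\le\sum_{r\mid q,\ r\mid m}r$. Writing $q=rv$ and summing over $v$,
\[
W_N(m)\le(1+\log N)\sum_{r\le N}\one_{r\mid m}.
\]
Expand the $j$th power, and group the tuples $(r_1,\dots,r_j)$ by their least
common multiple $L\le N^j$. Each $L$ arises from at most $\tau(L)^j$ tuples, where
the divisor function satisfies $\tau(L)\lesssim_\delta L^\delta$ for all
$\delta>0$. So for all $m\in\Z$,
\begin{equation}\label{e:div}
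W_N(m)^j\lesssim N^{\epsilon/2}\sum_{L\le N^j}\one_{L\mid m}.
\end{equation}
By \eqref{e:s}, the mass that $g_\lambda$ gives to the sphere $|n|^2=\nu$ is at
most a constant times
$\lambda^{-d}(1+\nu)^{\frac d2-1}e^{-\pi\nu/\lambda^2}
\lesssim\lambda^{-2}e^{-\nu/\lambda^2}$. Therefore, for $L\le\lambda^2$,
\[
\sum_{n\,:\,|n|^2\equiv\lambda^2\bmod L}g_\lambda(n)
\lesssim\lambda^{-2}\sum_{i\ge0}e^{-iL/\lambda^2}\lesssim\frac1L .
\]
Sum this over $L\le N^j$ and use \eqref{e:div}.
\end{proof}

This completes the proof of Theorem~\ref{t:lac}.

\section{The Highly Composite Case}\label{s:HC}

Following Cook \cite{C} and \cite{KLM}, we center the arcs at all fractions with
denominator $N!$. To reach exponents near one we do need a Euclidean result, the
theorem of Calder\'on and of Coifman and Weiss \cite{Ca,CW}; see also \cite{DR}.
It states that if $\inf_k\rho_{k+1}/\rho_k>1$, then the supremum of the spherical
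means of radii $\rho_k$ is bounded on $L^p(\R^d)$ for all $p>1$. By scaling, the
norm is unchanged when all the radii are multiplied by the same constant.

After discarding repetitions, the radii of Theorem~\ref{t:HC} are lacunary.
Constants may now depend on the sequence. We claim that Lemma~\ref{l:key} holds
with
\begin{equation}\label{e:HC}
\|M_1\|_{1+\epsilon}\lesssim N^{\epsilon}\|f\|_{1+\epsilon}.
\end{equation}
With $N\simeq1/\beta$, the bracket in \eqref{e:level} is then replaced by
$O(\beta^{-(1+\epsilon)^2})$, and the theorem follows.

By hypothesis, $O(N^\epsilon)$ of the radii have $\mu_k<6N$, and these go into
$M_1$. Put $L=N!$. For the other radii, $L^6$ divides $\lambda^2$. Fix a smooth
$\chi$ with $\one_{[-1,1]}\le\chi\le\one_{[-2,2]}$, and set
\[
\omega_\lambda(\alpha)=\sum_{a\in\Z}\chi\bigl(\lambda^2(\alpha-a/L)/N\bigr).
\]
The summands have disjoint supports, and every $q\le N$ divides $L$. Hence
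$0\le1-\omega_\lambda\le\one_{\T\setminus\Maj_\lambda}$. Insert
$1=(1-\omega_\lambda)+\omega_\lambda$ in \eqref{e:exact}. The first part gives
$M_2$, by \eqref{e:minor}. As $L\mid\lambda^2$, the second has kernel
\[
L\one_{L\mid|n|^2}\;g_\lambda(n)\;N\check\chi\bigl(N(|n|^2/\lambda^2-1)\bigr),
\]
where $\check\chi$ is the inverse Fourier transform of $\chi$. This is
$O(L\one_{L\mid|n|^2}\,\kappa_\lambda(n))$, where
\[
\kappa(x)=N\bigl(1+N\bigl||x|-1\bigr|\bigr)^{-d-1},
\qquad\kappa_\rho(x)=\rho^{-d}\kappa(x/\rho).
\]

The function $\kappa$ is radial, with integral $O(1)$. By polar coordinates and
the Euclidean theorem, $U\phi=\sup_\lambda\kappa_{\lambda/L}*|\phi|$ is bounded on
$L^{1+\epsilon}(\R^d)$, uniformly in $N$. Since $\lambda/L\ge N$, we have
$\kappa_{\lambda/L}(x)\simeq\kappa_{\lambda/L}(x')$ for $|x-x'|\le\sqrt d$.
Testing on functions constant on unit cubes, we see that the same formula defines
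a bounded operator $U$ on $\ell^{1+\epsilon}(\Z^d)$. We also get
$\kappa_\lambda(y+Lv)\simeq L^{-d}\kappa_{\lambda/L}(v)$ for $y\in[0,L)^d$. So the
second part is at most a constant times
\[
L^{1-d}\sum_{\substack{y\in\Z^d\cap[0,L)^d\\ L\mid|y|^2}}\
\sup_\lambda\sum_{v\in\Z^d}\kappa_{\lambda/L}(v)\,f(x-y-Lv).
\]
Each supremum is a translate of $U$ acting on the cosets of $L\Z^d$. There are
$O(L^{d-1})$ choices of $y$, since $|y|^2$ takes at most $dL$ values, each
$O(L^{d-2})$ times by \eqref{e:s}. This proves \eqref{e:HC}, and with it
Theorem~\ref{t:HC}.

\section{The Sharp Exponent}\label{s:sharp}

The positive half of Theorem~\ref{t:sharp} comes from an improvement of
Lemma~\ref{l:key}.

\begin{lemma}\label{l:sharp}
Lemma~\ref{l:key} holds with
$\|M_2\|_2\lesssim N^{\frac{3-d}2+2\epsilon}\|f\|_2$.
\end{lemma}

Now $N^{4-d}$ in \eqref{e:level} becomes $N^{3-d+4\epsilon}$. With
$N\simeq\beta^{-1/(d-2)}$, the bracket is $O(\beta^{-p})$ for any given
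$p>\frac{d-1}{d-2}$, once $\epsilon$ is small. We conclude as before.

The gain comes from summing over $q$ by orthogonality. Lai and Liu \cite{LL} also
use orthogonality between rational frequencies of different orders, in their
endpoint theorem for the full supremum. Here we obtain it by subtracting means
from the Ramanujan sums. We write $\E$ for the mean of a periodic function on
$\Z^d$. The \emph{order} of $\theta\in\mathbb Q^d$ is the least $r\ge1$ with
$r\theta\in\Z^d$.

\begin{proof}[Proof of Lemma~\ref{l:sharp}]
Put $R=N^2$, and choose $j$ as in \S\ref{s:lac}. As there, it suffices to treat
$\lambda>N^j\ge R^4$. Form the major arcs with $R$ in place of $N$. By
\eqref{e:minor}, their complement contributes $O(N^{4-d}\|f\|_2)$ to $\|M_2\|_2$,
and $4-d\le\frac{3-d}2$. This leaves the kernel $K_\lambda$ of \eqref{e:K}, with
$R$ in place of $N$.

Let $\gamma_q=\E\,\ram_q(|\cdot|^2-\lambda^2)$. Both $\ram_q$ and $\gamma_q$ are
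multiplicative in $q$, by the Chinese remainder theorem. By \eqref{e:Gauss},
$|\gamma_q|\lesssim q^{1-d/2}$, so $\sum_q|\gamma_q|\lesssim1$, uniformly in
$\lambda$. Let $\ram_q^\circ$ be multiplicative in $q$, and equal to
$\ram_q-\gamma_q$ at prime powers $q>1$. Expanding the products,
\[
\ram_q=\sum_{\substack{uv=q\\\gcd(u,v)=1}}\ram_u^\circ\,\gamma_v,
\qquad
|\ram_q^\circ|\le\sum_{uv=q}|\ram_u|\,|\gamma_v| .
\]
The identity shows that $\sum_{q\le Y}\ram_q=\sum_{q\le Y}b_q\ram_q^\circ$, with
scalars $b_q=b_q(Y,\lambda)=O(1)$. Taking $Y=R/\langle t\rangle$ for each $t$, we
obtain
\begin{equation}\label{e:centered}
|K_\lambda*f|\lesssim\sum_q\int_{h(q,t)\le R}
\bigl|\bigl(\ram_q^\circ(|\cdot|^2-\lambda^2)\,g_{\lambda,t}\bigr)*f\bigr|\,dt .
\end{equation}
The inequality shows that $\sum_{q\le N}|\ram_q^\circ|/q\lesssim W_N$. So the part
of \eqref{e:centered} with $h(q,t)\le N$ is controlled by \eqref{e:major}, and
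goes into $M_1$.

Consider the part with $N<h(q,t)\le R$. Factor $q=\prod_iq_i$ into powers of
distinct primes. Then $\ram_q^\circ(|\cdot|^2-\lambda^2)$ is a linear combination,
with coefficients of modulus one, of the at most $q$ functions
\[
P=\prod_i\bigl(P_{a_i/q_i}-\E P_{a_i/q_i}\bigr),
\qquad a_i\in\Z_{q_i}^\times .
\]
These do not depend on $\lambda$. Modulo $\Z^d$, each $\ell/q$ is uniquely a sum
$\sum_i\ell_i/q_i$. The coefficient $G(\ell)$ of $P$ is the product of the
corresponding coefficients of the factors. Hence $|G(\ell)|\le(2/q)^{d/2}$ by
\eqref{e:Gauss}. As each factor has mean zero, $G(\ell)=0$ unless the order of
$\ell/q$ has the same prime divisors as $q$.

Let $\Omega_q$ be the open $\frac12R^{-2}$-neighborhood of the rational points
whose order is at most $R$ and has the same prime divisors as $q$. Define $f_q$ by
$\widehat{f_q}=\one_{\Omega_q}\widehat f$. Rational points of order at most $R$
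are $R^{-2}$-separated, so a given $\xi$ is this close to at most one of them. If
that point has order $r$, the number of $q\le R$ with $\xi\in\Omega_q$ is at most
\[
\sum_{q\,:\,\xi\in\Omega_q}(R/q)^\epsilon
=R^\epsilon\prod_{\varpi\mid r}(\varpi^\epsilon-1)^{-1}\lesssim R^\epsilon .
\]
Here and below $\varpi$ denotes a prime. It follows that
\begin{equation}\label{e:orth}
\sum_{q\le R}\|f_q\|_2^2\lesssim N^{2\epsilon}\|f\|_2^2 .
\end{equation}

If $\xi\notin\Omega_q$, every nonzero term of \eqref{e:Poisson} has
$|q\xi-\ell|\ge\frac12R^{-2}$. By \eqref{e:tail}, for such $\xi$,
\[
|\widehat{Pg_{\lambda,t}}(\xi)|
\lesssim(q\langle t\rangle)^{-d/2}(R^3/\lambda)^{2d}.
\]
Use this for $f-f_q$, summing over the radii $\lambda>R^4$, and use
Lemma~\ref{l:L2} for $f_q$. The result is
\[
\Bigl\|\sup_{\lambda\in\Lambda,\ \lambda>R^4}|(Pg_{\lambda,t})*f|\Bigr\|_2
\lesssim q^{-\frac d2}\langle t\rangle^{\frac{1-d}2}
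\bigl(\|f_q\|_2+R^{-1}\|f\|_2\bigr).
\]
Sum over the functions $P$, integrate in $t$, and sum in $q$. By the
Cauchy--Schwarz inequality, \eqref{e:orth} and \eqref{e:w}, the contribution to
$\|M_2\|_2$ is at most a constant times
\[
\sum_{q\le R}w_q\bigl(\|f_q\|_2+R^{-1}\|f\|_2\bigr)
\lesssim\Bigl[\sum_qw_q^2\Bigr]^{1/2}N^\epsilon\|f\|_2
\lesssim N^{\frac{3-d}2+2\epsilon}\|f\|_2 . \qedhere
\]
\]
\end{proof}

It remains to construct the example in Theorem~\ref{t:sharp}. Like that of
Zienkiewicz, it exploits the freedom to choose $\lambda^2$ in any residue class.
The larger exponent comes from accumulating a small gain at each of many primes.

Let $p=\frac{d-1}{d-2}$. By interpolation with $\ell^\infty$, it is enough to make
$\Alac$ unbounded on $\ell^p$. Fix $\eta>0$ with $(2\eta)^p\le\eta/4$. Let $L$
range over the products of distinct primes $\varpi$ with $\eta\varpi^{d-2}\ge1$,
and set
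\[
f_L=\prod_{\varpi\mid L}\bigl(1+\eta\varpi^{d-2}\one_{\varpi\Z^d}\bigr),
\qquad
\Gamma_L=\prod_{\varpi\mid L}\Bigl(1+\frac\eta{2\varpi}\Bigr).
\]
By the Chinese remainder theorem,
\begin{equation}\label{e:fL}
1\le\E f_L^p\le\prod_{\varpi\mid L}\bigl(1+(2\eta\varpi^{d-2})^p\varpi^{-d}\bigr)
\le\prod_{\varpi\mid L}\Bigl(1+\frac\eta{4\varpi}\Bigr).
\end{equation}

Fix $x\in\Z^d$. The congruence $|n|^2\equiv|x|^2\bmod\varpi$ has at most
$2\varpi^{d-1}$ solutions in $\Z_\varpi^d$, and $n\equiv x$ is one of them. So the
average of $f_L(x-n)$ over the solutions $n\in\Z_L^d$ of
$|n|^2\equiv|x|^2\bmod L$ is at least $\Gamma_L$. This average is the limit, as
$X\to\infty$, of the averages over the solutions $n\in\Z^d$ with $0<|n|\le X$. The
latter are convex combinations of the numbers $A_\lambda f_L(x)$, in which the
weight of any fixed radius tends to zero. Therefore
\[
\limsup_{\lambda\to\infty}A_\lambda f_L(x)\ge\Gamma_L .
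\]

Enumerate the pairs $(L,x)$ with $x\in\Z_L^d$. For the $k$th pair, choose a radius
with $\lambda_k^2\ge2\lambda_{k-1}^2$ and $A_{\lambda_k}f_L(x)\ge\Gamma_L/2$. For
each $L$, the maximum of $A_{\lambda_k}f_L$ over finitely many $k$ is then at
least $\Gamma_L/2$ everywhere. Testing $\Alac$ on the restrictions of $f_L$ to
large cubes, and using \eqref{e:fL}, we get
\[
\|\Alac\|_{\ell^p\to\ell^p}\ge\frac{\Gamma_L}{2(\E f_L^p)^{1/p}}
\ge\frac12\prod_{\varpi\mid L}\frac{1+\eta/(2\varpi)}{1+\eta/(4\varpi)} .
\]
The product is unbounded in $L$, because $\sum_\varpi1/\varpi=\infty$. This
completes the proof of Theorem~\ref{t:sharp}.

\begin{thebibliography}{99}

\bibitem{AM} T.~C. Anderson and J.~Madrid, \emph{New bounds for discrete lacunary
spherical averages}, arXiv:2001.11557.

\bibitem{B85} J.~Bourgain, \emph{Estimations de certaines fonctions maximales},
C. R. Acad. Sci. Paris S\'er. I Math. \textbf{301} (1985), 499--502.

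\bibitem{B93} J.~Bourgain, \emph{Fourier transform restriction phenomena for
certain lattice subsets and applications to nonlinear evolution equations. I},
Geom. Funct. Anal. \textbf{3} (1993), 107--156.

\bibitem{Ca} C.~P. Calder\'on, \emph{Lacunary spherical means}, Illinois J. Math.
\textbf{23} (1979), 476--484.

\bibitem{CW} R.~R. Coifman and G.~Weiss, \emph{Book review: Littlewood--Paley and
multiplier theory}, Bull. Amer. Math. Soc. \textbf{84} (1978), 242--250.

\bibitem{C} B.~Cook, \emph{A note on discrete spherical averages over sparse
sequences}, arXiv:1808.03822.

\bibitem{CH} B.~Cook and K.~Hughes, \emph{Bounds for lacunary maximal functions
given by Birch--Magyar averages}, Trans. Amer. Math. Soc. \textbf{374} (2021);
arXiv:1905.09189.

\bibitem{DR} J.~Duoandikoetxea and J.~L. Rubio de Francia, \emph{Maximal and
singular integral operators via Fourier transform estimates}, Invent. Math.
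\textbf{84} (1986), 541--561.

\bibitem{H} K.~Hughes, \emph{The discrete spherical averages over a family of
sparse sequences}, J. Anal. Math. \textbf{138} (2019); arXiv:1609.04313.

\bibitem{H26} K.~Hughes, \emph{A conjecture for arithmetic spherical maximal
functions}, arXiv:2605.22712.

\bibitem{I} A.~D. Ionescu, \emph{An endpoint estimate for the discrete spherical
maximal function}, Proc. Amer. Math. Soc. \textbf{132} (2004), 1411--1417.

\bibitem{KLM} R.~Kesler, M.~T. Lacey and D.~Mena Arias, \emph{Lacunary discrete
spherical maximal functions}, New York J. Math. \textbf{25} (2019), 541--557.

\bibitem{LL} X.~Lai and S.~Liu, \emph{Endpoint weak-type bounds for the discrete
spherical maximal function}, arXiv:2612.26937.

\bibitem{LLLS} S.~Lee, J.~Li, C.-W. Liang and C.-Y. Shen, \emph{On endpoint
estimates for discrete spherical averages over sparse sequences},
arXiv:2608.03004.

\bibitem{LMNW} N.~Lyall, A.~Magyar, A.~Newman and P.~Woolfitt, \emph{The discrete
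spherical maximal function: a new proof of $\ell^2$-boundedness},
arXiv:2301.11352.

\bibitem{M} A.~Magyar, \emph{$L^p$-bounds for spherical maximal operators on
$\mathbf Z^n$}, Rev. Mat. Iberoamericana \textbf{13} (1997), 307--317.

\bibitem{MSW} A.~Magyar, E.~M. Stein and S.~Wainger, \emph{Discrete analogues in
harmonic analysis: spherical averages}, Ann. of Math. (2) \textbf{155} (2002),
189--208.

\bibitem{SW} E.~M. Stein and G.~Weiss, \emph{Introduction to Fourier analysis on
Euclidean spaces}, Princeton University Press, 1971.

\end{thebibliography}

\end{document}
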